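\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\Z}{\mathbb Z}
\newcommand{\X}{\mathbf X}
\newcommand{\Y}{\mathbf Y}
\newcommand{\AO}{\mathcal O}
\newcommand{\hyp}{\hat{\mathfrak h}}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\Lk}{Lk}
\DeclareMathOperator{\Src}{Src}
\DeclareMathOperator{\Snk}{Snk}
\DeclareMathOperator{\ind}{in}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\Out}{Out}

\title{Two-dimensional non-hyperbolic subgroups\\ of cubulated hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

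\begin{document}
\maketitle

\begin{abstract}
We construct a finite aspherical 2-complex whose fundamental group embeds in a cubulated hyperbolic group but is not hyperbolic. Thus Baumslag--Solitar subgroups are not the only obstruction to hyperbolicity, even in dimension two. We deduce that there is a closed aspherical 4-manifold whose fundamental group is a non-hyperbolic subgroup of a hyperbolic group.
\end{abstract}

\section{Introduction}

Since the work of Sageev \cite{Sag95}, many hyperbolic groups have been shown to be \emph{cubulated}, that is, to act properly and cocompactly on a CAT(0) cube complex. Such groups are virtually special by Agol \cite{Ago13}, and their quasiconvex subgroups are again hyperbolic and cubulated \cite{Hag08,SaWi15}. Beeker and Lazarovich \cite{BeLa18} showed that quasiconvexity can be read off from finiteness properties: a finitely presented subgroup is quasiconvex if and only if its stabilizers of all intersections of hyperplanes are finitely presented. In low dimensions less is needed. By \cite[Theorem 1.2]{BeLa18}, finitely generated hyperplane stabilizers suffice when the subgroup is a free or surface group, or when the cube complex is two-dimensional.

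A subgroup that is not quasiconvex need not be hyperbolic. Rips \cite{Rip82} found finitely generated subgroups of hyperbolic groups that are not finitely presented. Brady \cite{Bra99} found a finitely presented one that is not of type $F_3$, and Llosa Isenrich and Py \cite{LlPy24} found subgroups of type $F_n$ but not $F_{n+1}$ for every $n$. None of these groups has a finite classifying space. For groups that have one, the first question in Bestvina's list \cite{Bes04} asks the following. If the group contains no Baumslag--Solitar subgroup, must it be hyperbolic? Must it be hyperbolic if it embeds in a hyperbolic group?

Italiano, Martelli and Migliorini \cite{IMM23} answered both parts negatively, using a hyperbolic 5-manifold that fibers over the circle. Their group has cohomological dimension 4 and lies in a hyperbolic group of dimension 5. To our knowledge the question has remained open in dimensions 2 and 3, where the known results are positive. Gersten \cite{Ger96} proved that finitely presented subgroups of hyperbolic groups of cohomological dimension 2 are hyperbolic. Geometrization gives a positive answer for closed 3-manifold groups, and a positive answer for one-relator groups was recently announced in \cite{Ope26}.

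We show that the answer is negative already in dimension two.

\begin{theorem}\label{thm:main}
There is a finite aspherical 2-complex whose fundamental group embeds in a cubulated hyperbolic group and is not hyperbolic. In particular, it is a non-hyperbolic group without Baumslag--Solitar subgroups.
\end{theorem}

The group is the kernel of a map onto $\Z$. Theorem \ref{thm:main} is contained in the case $d=3$ of the following statement.

\begin{theorem}\label{thm:fiber}
For $d=3$ and $d=4$ there is a short exact sequence
\[1\to N\to G\to\Z\to1\]
with the following properties.
\begin{enumerate}
\item\label{it:G} The group $G$ is torsion-free hyperbolic of cohomological dimension $d$. It is the fundamental group of a compact locally CAT$(-1)$ complex $\X$, which subdivides into a $d$-dimensional non-positively curved cube complex.
\item\label{it:N} The group $N$ has a finite classifying space of dimension $d-1$.
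\item\label{it:nonhyp} The group $N$ is not hyperbolic.
\item\label{it:stab} For every hyperplane $\hyp$ of the universal cover of $\X$, the group $\Stab_N(\hyp)$ is finitely generated. If $d=4$ it is finitely presented.
\end{enumerate}
\end{theorem}

It is instructive to compare the case $d=3$ with a closed fibered hyperbolic 3-manifold. There too the fiber is a finite aspherical 2-complex, but it has negative Euler characteristic and hyperbolic fundamental group. Our complex $\X$ is glued from right-angled hyperbolic dodecahedra and branches along their faces, and its fiber has \emph{positive} Euler characteristic. This is what rules out hyperbolicity of $N$. The two cases also differ in their hyperplane stabilizers. For a surface fiber, some of them must be infinitely generated by \cite[Theorem 1.2]{BeLa18}. Parts (\ref{it:nonhyp}) and (\ref{it:stab}) show that this theorem does not extend from free and surface groups to all two-dimensional groups.

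Theorem \ref{thm:fiber} determines all the dimensions in which the second part of Bestvina's question has a negative answer.

\begin{corollary}\label{cor:pairs}
The following are equivalent for integers $m\le n$.
\begin{enumerate}
\item Some hyperbolic group of cohomological dimension $n$ has a non-hyperbolic subgroup of cohomological dimension $m$ with a finite classifying space.
\item $m\ge2$ and $n\ge3$.
\end{enumerate}
\end{corollary}

Since a 2-complex can be thickened to a 4-manifold, we also obtain a manifold example in the first dimension that geometrization allows.

\begin{corollary}\label{cor:manifold}
There is a closed aspherical 4-manifold whose fundamental group embeds in a hyperbolic group and is not hyperbolic.
\end{corollary}

Our main tool is a complex built from acyclic orientations. Let $P$ be the right-angled dodecahedron or 120-cell, and let $\Gamma$ be the graph in which two facets of $P$ are joined when they are disjoint. We take one copy of $P$, called a chamber, for each acyclic orientation of $\Gamma$. Two chambers are glued along the facet $s$ when their orientations agree away from $s$. In an infinite cyclic cover the chambers have heights, and a chamber is the lowest one along its facet $s$ exactly when $s$ is a source. An acyclic orientation always has a source, and its sources are facets with a common point. Therefore every chamber collapses downwards. Using sinks, every chamber also collapses upwards, and so the cover has the homotopy type of a single level.

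This is a form of Bestvina--Brady Morse theory \cite{BeBr97}. The closest earlier construction is that of Lafont, Minemyer, Sorcar, Stover and Wells \cite{LMSSW25}, which is based on the game of Jankiewicz, Norin and Wise \cite{JNW21}. They attach a binary variable to each pair of non-adjacent vertices of a flag complex. In our language their states are \emph{all} the orientations of $\Gamma$, and the observation that the sources span a simplex comes from their work. Italiano, Migliorini and Ng \cite{IMN26} used the same states to obtain finitely presented kernels in all dimensions $d\ge3$, including kernels not of type $F_3$ when $d=3$. For our polytopes, an orientation with no source would contribute a critical point of index $d$. The new step is to discard all orientations that contain a directed cycle, and to prove that the remaining complex is still negatively curved (Lemma \ref{lem:flag}). The combinatorics of sources that we use goes back to Cartier and Foata \cite{CaFo69}, and the operation of turning a vertex into a source is studied in \cite{AtDi10,MSS15}. As in \cite{IMM23}, the proof that the kernel is not hyperbolic goes through its outer automorphisms.

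We remark that the construction stops at $d=4$, since there are no compact right-angled hyperbolic polytopes of higher dimension. We also do not know whether the 2-complex in Theorem \ref{thm:main} can be chosen to be non-positively curved.

\section{Preliminaries}

\subsection{Polyhedral complexes}\label{sec:complexes}

We refer to \cite{BrHa99} for background. A simplicial complex is \emph{flag} if every set of pairwise adjacent vertices spans a simplex. It is \emph{flag-no-square} if moreover its 1-skeleton has no induced cycle of length 4. We regard the empty set as a simplex. Links in flag complexes, and joins of flag complexes, are flag.

We use two forms of Gromov's link condition \cite[Theorems II.5.2 and II.5.18]{BrHa99}. A finite cube complex whose vertex links are flag simplicial complexes is non-positively curved. A finite complex of compact right-angled hyperbolic polytopes whose vertex links are flag simplicial complexes is locally CAT$(-1)$. A connected complex of the second kind is aspherical, and its fundamental group is torsion-free and hyperbolic.

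Suppose that a cell $e'$ of a polyhedral complex is a facet of a cell $e$, and that $e$ is the only cell properly containing $e'$. Removing the interiors of $e$ and $e'$ is an \emph{elementary collapse}. The resulting subcomplex is a deformation retract of the original one.

\subsection{Right-angled polytopes}\label{sec:polytopes}

Throughout the paper $d\in\{2,3,4\}$, and $P\subset\mathbb H^d$ is respectively the regular right-angled pentagon, dodecahedron or 120-cell. The pentagon serves only as an example.

Let $\{F_s\}_{s\in S}$ be the facets of $P$, so that $|S|=5$, $12$ or $120$. For $\sigma\subseteq S$ put $F_\sigma=\bigcap_{s\in\sigma}F_s$, with $F_\emptyset=P$. The \emph{nerve} $L$ is the simplicial complex of all $\sigma$ with $F_\sigma\neq\emptyset$. The polytope $P$ is simple, so its faces are the sets $F_\sigma$ with $\sigma\in L$, and $\dim F_\sigma=d-|\sigma|$. The nerve is the boundary of the pentagon, of the icosahedron or of the 600-cell. It is well known that these three complexes are flag-no-square; see for instance \cite{PrSw09}.

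Let $\Gamma$ be the graph with vertex set $S$ in which $s$ and $t$ are joined if $F_s\cap F_t=\emptyset$. It is the complement of the 1-skeleton of $L$. Since $L$ is flag, the simplices of $L$ are exactly the \emph{independent} sets of $\Gamma$, that is, the sets that span no edge. The graph $\Gamma$ is regular, of degree $\delta=2$, $6$ or $107$. It is connected because $2\delta\ge|S|-1$.

\begin{lemma}\label{lem:cycles}
An induced cycle of $\Gamma$ contains at most two vertices of any independent set.
\end{lemma}

\begin{proof}
A cycle with three pairwise non-adjacent vertices has length at least 6. Let $x_1,x_2,\dots,x_\ell$ be an induced cycle of $\Gamma$ with $\ell\ge6$. The only edges of $\Gamma$ among $x_1,x_2,x_4,x_5$ are $x_1x_2$ and $x_4x_5$. Hence $x_1,x_4,x_2,x_5$ is an induced 4-cycle of $L$, a contradiction.
\end{proof}

\subsection{Acyclic orientations}

An orientation of a graph is \emph{acyclic} if it has no directed cycle. A linear order on the vertices induces an acyclic orientation, in which each edge points to its later endpoint. Every acyclic orientation of a finite graph arises in this way. A vertex is a \emph{source} if no edge points to it, and a \emph{sink} if all its edges point to it. We write $\Src(o)$ and $\Snk(o)$ for the sets of sources and sinks of an orientation $o$.

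For $\sigma\in L$, let $\Gamma-\sigma$ be the subgraph induced on $S\setminus\sigma$, and let $\AO(\sigma)$ be its set of acyclic orientations. We abbreviate $\AO=\AO(\emptyset)$. If $\sigma\subseteq\tau$ and $o\in\AO(\sigma)$, we denote by $o_\tau\in\AO(\tau)$ the restriction of $o$ to $\Gamma-\tau$.

\begin{lemma}\label{lem:orientations}
\leavevmode
\begin{enumerate}
\item\label{o:source} For $o\in\AO$, the sets $\Src(o)$ and $\Snk(o)$ are non-empty simplices of $L$.
\item\label{o:extend} Every $o\in\AO(\sigma)$ has exactly one extension $o'\in\AO$ with $\sigma\subseteq\Src(o')$, and exactly one extension $o''\in\AO$ with $\sigma\subseteq\Snk(o'')$.
\item\label{o:induced} If an orientation of a graph has a directed cycle, then it has an induced directed cycle.
\end{enumerate}
\end{lemma}

\begin{proof}
For (\ref{o:source}), the first vertex of a linear order inducing $o$ is a source and the last is a sink. No edge joins two sources or two sinks.

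For (\ref{o:extend}), each edge that is not in $\Gamma-\sigma$ has exactly one endpoint in $\sigma$, and has to point away from it in $o'$. This defines $o'$. It is acyclic because a directed cycle does not pass through a source. The same argument applies to $o''$.

For (\ref{o:induced}), a chord of a directed cycle forms a shorter directed cycle together with one of the two arcs between its endpoints. So a shortest directed cycle has no chords.
\end{proof}

\section{The complex of acyclic orientations}

In this section we define the complex $\X$ and show that it is negatively curved.

\begin{definition}
For $x\in P$ let $\sigma(x)=\{s\in S\mid x\in F_s\}$. The \emph{complex of acyclic orientations} is $\X=(\AO\times P)/\!\sim$, where
\[(o,x)\sim(o',x')\quad\text{if and only if}\quad x=x'\ \text{ and }\ o_{\sigma(x)}=o'_{\sigma(x)}.\]
\end{definition}

The restriction maps $\AO\to\AO(\sigma)$ are onto by Lemma \ref{lem:orientations}(\ref{o:extend}). Thus $\X$ is a finite polyhedral complex with one cell $(\sigma,o)$, isometric to $F_\sigma$, for each $\sigma\in L$ and $o\in\AO(\sigma)$. We call $\sigma$ the \emph{type} of the cell. The faces of $(\sigma,o)$ are the cells $(\tau,o_\tau)$ with $\sigma\subseteq\tau\in L$. The cells of type $\emptyset$ are the \emph{chambers}. Every cell is embedded, as one sees from the projection $\X\to P$.

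\begin{example}\label{ex:pentagon}
Let $P$ be the pentagon. Then $\Gamma$ is a 5-cycle, and 30 of its 32 orientations are acyclic. Deleting one vertex leaves a path with three edges. Deleting two non-adjacent vertices leaves an edge and an isolated vertex. So $\X$ has 30 pentagons, $5\cdot8=40$ edges and $5\cdot2=10$ vertices, and $\chi(\X)=0$.

Consider a vertex $(\{s,t\},o)$ of $\X$. There are four ways to orient the two edges of $\Gamma$ at $s$, and four ways at $t$. Exactly one of the sixteen combinations creates a directed cycle. The link of the vertex is therefore the complete bipartite graph $K_{4,4}$ with one edge removed.
\end{example}

In general the links of $\X$ are obtained from joins of finite sets by removing the simplices that create directed cycles. When $d\ge3$, such a removal could leave an empty triangle. The next lemma shows that it does not.

The \emph{link} $\Lk(e)$ of a cell $e=(\sigma,o)$ has one simplex of dimension $|\sigma\setminus\rho|-1$ for each cell $(\rho,o')$ properly containing $e$. Its vertices are the pairs $(s,a)$, where $s\in\sigma$ and $a\in\AO(\sigma\setminus\{s\})$ extends $o$. The vertices of the simplex given by $(\rho,o')$ are the pairs $(s,o'_{\sigma\setminus\{s\}})$ with $s\in\sigma\setminus\rho$.

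\begin{lemma}\label{lem:flag}
For every cell $e$ of $\X$, the link $\Lk(e)$ is a flag simplicial complex.
\end{lemma}

\begin{proof}
Let $e=(\sigma,o)$. A vertex $(s,a)$ of the link specifies the directions of the edges of $\Gamma$ at $s$. Since $\sigma$ is independent, different elements of $\sigma$ have no edge in common. Hence vertices $(s_1,a_1),\dots,(s_m,a_m)$ with distinct $s_i$ determine a unique orientation $o'$ of $\Gamma-\rho$ that extends all the $a_i$, where $\rho=\sigma\setminus\{s_1,\dots,s_m\}$. They are the vertices of a simplex if and only if $o'$ is acyclic, and in that case the simplex is unique. So $\Lk(e)$ is simplicial.

Now suppose that $(s_1,a_1),\dots,(s_m,a_m)$ are pairwise adjacent, where $m\ge2$. Then the $s_i$ are distinct, and we can form $o'$ as above. If $o'$ is not acyclic, then by Lemma \ref{lem:orientations}(\ref{o:induced}) it has a directed cycle that is induced in $\Gamma-\rho$, and hence in $\Gamma$. By Lemma \ref{lem:cycles} this cycle contains at most two vertices of $\sigma$. It is therefore a directed cycle of the orientation determined by $a_i$ and $a_j$, for some $i\neq j$. This contradicts the adjacency of $(s_i,a_i)$ and $(s_j,a_j)$.
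\end{proof}

Since $P$ is simple, $\X$ has a \emph{cubical subdivision}. Its vertices are the barycenters of the cells of $\X$. It has one cube for each pair of cells $e'\subseteq e''$, and the vertices of this cube are the barycenters of the cells $e$ with $e'\subseteq e\subseteq e''$.

\begin{proposition}\label{prop:curvature}
The complex $\X$ is connected and locally CAT$(-1)$. Its cubical subdivision is non-positively curved.
\end{proposition}

\begin{proof}
If two linear orders on $S$ differ by moving one vertex $s$ to the front, the corresponding chambers share their facet of type $s$. Any two linear orders are related by a sequence of such moves, so $\X$ is connected. It is locally CAT$(-1)$ by Lemma \ref{lem:flag} and the link condition.

Let $e$ be a cell of type $\sigma$. A cube at the barycenter of $e$ is given by a face $e'$ of $e$ together with a cell $e''$ containing $e$. So the link of this barycenter is the join $\Lk_L(\sigma)*\Lk(e)$, which is flag.
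\end{proof}

We write $G=\pi_1(\X)$. By Proposition \ref{prop:curvature}, it is a torsion-free cubulated hyperbolic group.

\begin{lemma}\label{lem:dimension}
If $d=3$ or $d=4$, then $\cd G=d$.
\end{lemma}

\begin{proof}
As $\X$ is aspherical of dimension $d$, it is enough to find a non-zero $d$-cycle with coefficients in $\Z/2$. The polytope $P$ is centrally symmetric and opposite facets are disjoint. So $S$ is partitioned into pairs, each of which is an edge of $\Gamma$. Fix an ordering of these pairs, and consider the linear orders on $S$ that list the pairs one after the other, each pair in either order. Let $\AO'$ be the set of orientations they induce.

An element of $\AO'$ is specified by a free choice of direction on the edge of each pair. Its restriction to $\Gamma-\{s\}$ forgets exactly one of these choices. Hence every facet of a chamber in $\AO'$ lies in exactly two chambers of $\AO'$, and the sum of these chambers is the required cycle.
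\end{proof}

\section{The cyclic cover}

We now define the map $G\to\Z$ by describing the associated cover.

Let $\sigma\subseteq\tau$ be simplices of $L$, and let $o\in\AO(\sigma)$. No edge of $\Gamma$ joins a vertex $t\in\tau\setminus\sigma$ to $\sigma$, so all $\delta$ edges at $t$ are oriented by $o$. Let $\ind_t(o)$ be the number of them that point to $t$, and for $\rho\subseteq\tau\setminus\sigma$ put $\ind_\rho(o)=\sum_{t\in\rho}\ind_t(o)$. If $\sigma\subseteq\tau\subseteq\upsilon$ are simplices and $t\in\upsilon\setminus\tau$, then restricting to $\Gamma-\tau$ removes no edge at $t$. Therefore
\begin{equation}\label{eq:cocycle}
\ind_{\upsilon\setminus\sigma}(o)=\ind_{\tau\setminus\sigma}(o)+\ind_{\upsilon\setminus\tau}(o_\tau).
\end{equation}

\begin{definition}
Let $\Y$ be the polyhedral complex with one cell $(\sigma,o,k)$, isometric to $F_\sigma$, for each $\sigma\in L$, $o\in\AO(\sigma)$ and $k\in\Z$. The face of $(\sigma,o,k)$ of type $\tau\supseteq\sigma$ is
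\[\bigl(\tau,\ o_\tau,\ k-\ind_{\tau\setminus\sigma}(o)\bigr).\]
The cell $(\emptyset,o,h)$ is called a \emph{chamber of height} $h$.
\end{definition}

The face relations are consistent by (\ref{eq:cocycle}). The group $\Z$ acts on $\Y$ by translating the last coordinate. This action is free on cells and its quotient is $\X$. So $\Y\to\X$ is a $\Z$-cover, possibly disconnected. Let $\phi:G\to\Z$ be its monodromy and put $N=\ker\phi$. The components of $\Y$ are isomorphic to each other, and each is aspherical with fundamental group $N$.

\begin{lemma}\label{lem:components}
The image of $\phi$ contains $2\Z$. In particular $G/N\cong\Z$, and $\Y$ has at most two components.
\end{lemma}

\begin{proof}
Let $st$ be an edge of $\Gamma$. Let $o$ be induced by a linear order that begins with $s,t$, and let $o'$ be induced by the same order with $s$ and $t$ exchanged. These orientations differ only on the edge $st$, and
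\[\ind_s(o)=0,\qquad \ind_s(o')=1,\qquad \ind_t(o')=0,\qquad \ind_t(o)=1.\]
So the chambers $(\emptyset,o,0)$ and $(\emptyset,o',1)$ share their facet of type $s$, and the chambers $(\emptyset,o',1)$ and $(\emptyset,o,2)$ share their facet of type $t$. Thus translation by 2 preserves a component of $\Y$.
\end{proof}

The \emph{span} of a cell $e=(\sigma,o,k)$ is the real interval $I(e)=[k,\,k+\delta|\sigma|]$. The following lemma shows that it is the range of heights at which $e$ is present.

\begin{lemma}\label{lem:span}
Let $e=(\sigma,o,k)$ be a face of a chamber $c=(\emptyset,o',h)$. Then $h\in I(e)$, and
\[h=\min I(e)\iff\sigma\subseteq\Src(o'),\qquad h=\max I(e)\iff\sigma\subseteq\Snk(o').\]
Every cell $e$ lies in exactly one chamber of height $\min I(e)$ and in exactly one chamber of height $\max I(e)$.
\end{lemma}

\begin{proof}
The chambers containing $e$ are the cells $(\emptyset,o',k+\ind_\sigma(o'))$, where $o'\in\AO$ extends $o$. For $s\in\sigma$ we have $0\le\ind_s(o')\le\delta$. The first inequality is an equality exactly when $s$ is a source, and the second exactly when $s$ is a sink. The last statement now follows from Lemma \ref{lem:orientations}(\ref{o:extend}).
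\end{proof}

We call these two chambers the \emph{lowest} and the \emph{highest} chamber of $e$. By the lemma, $I(e)$ is the smallest interval that contains the heights of all chambers containing $e$. In particular,
\begin{equation}\label{eq:nested}
e\subseteq e'\quad\Longrightarrow\quad I(e')\subseteq I(e).
\end{equation}

\section{Collapsing sequences}

Our next goal is to collapse $\Y$ onto a single level. For $a\le b$ in $\frac12+\Z$, let $\Y[a,b]$ consist of the cells whose span meets $[a,b]$. It is a subcomplex by (\ref{eq:nested}). It is finite, since it contains finitely many lifts of each cell of $\X$. We define the \emph{level}
\[\Y_0=\Y[\tfrac12,\tfrac12].\]
The span of a chamber is a single integer. So $\Y_0$ contains no chambers, and its dimension is at most $d-1$.

\begin{example}
We continue Example \ref{ex:pentagon}. Here $\delta=2$, so an edge has a span of length 2 and a vertex has a span of length 4. The level $\Y_0$ is a graph with 80 edges and 40 vertices.

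An acyclic orientation of the 5-cycle has one or two sources. Accordingly, when the pentagons are added in order of increasing height, each one brings either a single new edge, or two consecutive new edges and their common vertex. In both cases it is attached along an arc, and the homotopy type does not change. A pentagon for a cyclic orientation would have been attached along its whole boundary.
\end{example}

\begin{lemma}\label{lem:collapse}
Both $\Y[a,b+1]$ and $\Y[a-1,b]$ collapse onto $\Y[a,b]$.
\end{lemma}

\begin{proof}
Put $h=b+\frac12$. The cells of $\Y[a,b+1]$ that are not in $\Y[a,b]$ are those with $\min I(e)=h$. For a chamber $c$ of height $h$, let $\mathcal C(c)$ be the set of cells whose lowest chamber is $c$. By Lemma \ref{lem:span} these sets partition the new cells. Moreover, if $c=(\emptyset,o,h)$, then $\mathcal C(c)$ consists of the faces of $c$ whose type is contained in $\Src(o)$.

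Suppose that $e\in\mathcal C(c)$ is contained in a cell $e'$ of $\Y[a,b+1]$. By (\ref{eq:nested}) we have $\min I(e')\ge h$, and hence $\min I(e')=h$. The lowest chamber of $e'$ contains $e$ and has height $h$, so it is $c$. Thus $e'\in\mathcal C(c)$. We may therefore treat each set $\mathcal C(c)$ separately.

Denote by $c_\sigma$ the face of $c$ of type $\sigma$. By Lemma \ref{lem:orientations}(\ref{o:source}), $\Src(o)$ is a non-empty simplex of $L$. Choose $s\in\Src(o)$. Then $\mathcal C(c)$ is partitioned into the pairs
\[\bigl(c_\sigma,\ c_{\sigma\cup\{s\}}\bigr),\qquad \sigma\subseteq\Src(o)\setminus\{s\}.\]
Remove these pairs in order of non-decreasing $|\sigma|$. The cells of $\Y[a,b+1]$ that properly contain $c_{\sigma\cup\{s\}}$ are the cells $c_\rho$ with $\rho\subsetneq\sigma\cup\{s\}$. Unless $\rho=\sigma$, we have $\rho\setminus\{s\}\subsetneq\sigma$, so $c_\rho$ was removed earlier. Each removal is therefore an elementary collapse.

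For $\Y[a-1,b]$, the new cells are those with $\max I(e)=a-\frac12$. The same proof applies with highest chambers and sinks in place of lowest chambers and sources.
\end{proof}

\begin{proposition}\label{prop:level}
The inclusion $\Y_0\subseteq\Y$ is a homotopy equivalence. Hence each component of $\Y_0$ is a finite classifying space for $N$ of dimension at most $d-1$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:collapse}, each complex $\Y[\frac12-n,\frac12+n]$ deformation retracts onto $\Y_0$. Every compact subset of $\Y$ lies in one of them. So the inclusion is a weak homotopy equivalence, and Whitehead's theorem applies.
\end{proof}

\begin{lemma}\label{lem:euler}
Let $u$ be the number of acyclic orientations of $\Gamma$ with exactly one source. Then $u\ge|S|$ and
\[\chi(\Y_0)=(-1)^{d-1}\,\delta u.\]
\end{lemma}

\begin{proof}
Given $s\in S$, order the vertices of the connected graph $\Gamma$ by non-decreasing distance from $s$. Every vertex other than $s$ has an earlier neighbor, so $s$ is the only source of the induced orientation. Hence $u\ge|S|$.

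The cell $(\sigma,o,k)$ lies in $\Y_0$ if and only if $k\le0<k+\delta|\sigma|$. So each cell of $\X$ of type $\sigma$ has $\delta|\sigma|$ lifts in $\Y_0$. By Lemma \ref{lem:orientations}(\ref{o:extend}), $|\AO(\sigma)|$ is the number of $o\in\AO$ with $\sigma\subseteq\Src(o)$. Therefore
\[\chi(\Y_0)=\delta\sum_{\sigma\in L}(-1)^{d-|\sigma|}\,|\sigma|\,|\AO(\sigma)|
=(-1)^d\,\delta\sum_{o\in\AO}\ \sum_{\sigma\subseteq\Src(o)}(-1)^{|\sigma|}\,|\sigma|.\]
If $o$ has $m$ sources, the inner sum is $\sum_j(-1)^j j\binom mj$. This equals $-1$ for $m=1$ and $0$ for $m\ge2$.
\end{proof}

The same filtration describes the hyperplanes of the cubical subdivision. For them, some of the steps are no longer collapses.

\begin{lemma}\label{lem:hyperplanes}
Let $\hyp$ be a hyperplane of the universal cover of $\X$. Then $\Stab_N(\hyp)$ is finitely generated if $d=3$, and finitely presented if $d=4$.
\end{lemma}

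\begin{proof}
The cubical subdivision of $P$ has one hyperplane $P_s$ for each $s\in S$. It is a copy of $F_s$ pushed into $P$. It meets $F_\sigma$ exactly when $\sigma\in\Lk_L(s)$, and the intersection is then the copy of $F_{\sigma\cup\{s\}}$. Let $\mathbf H$ be the preimage of $P_s$ in $\Y$. We give it the cell structure whose cells are its intersections with the cells of $\Y$. For a suitable $s$, the hyperplane $\hyp$ is the universal cover of a component of $\mathbf H$, and $\Stab_N(\hyp)$ is the fundamental group of that component.

Consider the passage from $\mathbf H\cap\Y[a,b]$ to $\mathbf H\cap\Y[a,b+1]$. Let $c=(\emptyset,o,h)$ be a new chamber, and let $\tau$ be the set of sources of $o$ that are vertices of $\Lk_L(s)$. Since $L$ is flag, $\tau$ is a simplex of $\Lk_L(s)$. The set $\mathcal C(c)$ contributes the cells $\mathbf H\cap c_\sigma$ with $\sigma\subseteq\tau$. If $\tau\neq\emptyset$, they collapse in pairs as in Lemma \ref{lem:collapse}. If $\tau=\emptyset$, the contribution is a single cell of dimension $d-1$. The passage to $\mathbf H\cap\Y[a-1,b]$ is symmetric.

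Up to homotopy, $\mathbf H$ is thus obtained from the finite complex $\mathbf H\cap\Y_0$ by attaching cells of dimension $d-1$. For $d\ge3$ this does not change the set of components. Attaching 2-cells replaces each fundamental group by a quotient, and attaching 3-cells leaves it unchanged.
\end{proof}

\section{Non-hyperbolic subgroups}

It remains to show that $N$ is not hyperbolic, and to derive the corollaries. The following lemma is well known and goes back to Paulin \cite{Pau91} and Rips and Sela \cite{RiSe94}. We recall how it follows from two standard theorems about a torsion-free one-ended hyperbolic group $A$.
\begin{enumerate}
\item[(a)] If $\Out(A)$ is infinite, then $A$ splits over an infinite cyclic subgroup \cite{Pau91,BeFe95}.
\item[(b)] If $A$ splits over an infinite cyclic subgroup and is not a closed surface group, then $A$ has a canonical non-trivial splitting as a finite graph of groups with infinite cyclic edge groups. In particular, the automorphisms of $A$ permute the conjugacy classes of these edge groups \cite{Bow98}.
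\end{enumerate}

\begin{lemma}\label{lem:hyperbolic fiber}
Let $G$ be a torsion-free hyperbolic group, and let $N$ be a hyperbolic normal subgroup with $G/N\cong\Z$. Then $N$ is a free product of a finitely generated free group and finitely many closed hyperbolic surface groups. In particular, $\cd N\le2$ and $\chi(N)\le1$.
\end{lemma}

\begin{proof}
By the theorems of Grushko and Stallings, $N$ is a free product of a finitely generated free group and finitely many one-ended hyperbolic groups. Automorphisms of $N$ permute the conjugacy classes of the one-ended factors. So each such factor $A$ is normalized by some $g\in G\setminus N$.

No non-zero power of $g$ preserves a non-trivial conjugacy class of $A$. Otherwise an element of $G\setminus N$ would commute with a non-trivial element of $N$, and the two would generate a copy of $\Z^2$ in $G$. In particular $g$ has infinite order in $\Out(A)$, and by (a) the group $A$ splits over an infinite cyclic subgroup. If $A$ were not a closed surface group, then by (b) a non-zero power of $g$ would preserve the conjugacy class of a generator of an edge group. This is a contradiction.
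\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:fiber}]
Let $G=\pi_1(\X)$ and $N=\ker\phi$. By Lemma \ref{lem:components}, $G/N\cong\Z$. Part (\ref{it:G}) of Theorem \ref{thm:fiber} follows from Proposition \ref{prop:curvature} and Lemma \ref{lem:dimension}. Since $\cd G\le\cd N+1$, we have $\cd N\ge d-1$. Together with Proposition \ref{prop:level}, this gives part (\ref{it:N}) and $\cd N=d-1$. Part (\ref{it:stab}) is Lemma \ref{lem:hyperplanes}.

We prove part (\ref{it:nonhyp}). If $d=4$, then $\cd N=3$, so $N$ is not hyperbolic by Lemma \ref{lem:hyperbolic fiber}. If $d=3$, then Lemma \ref{lem:euler} gives $\chi(\Y_0)\ge6\cdot12$. The complex $\Y_0$ has at most two components, and each is a classifying space for $N$. Hence $\chi(N)\ge36$, and again $N$ is not hyperbolic by Lemma \ref{lem:hyperbolic fiber}.

For Theorem \ref{thm:main}, take a component of $\Y_0$ with $d=3$, and recall that hyperbolic groups contain no Baumslag--Solitar subgroups.
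\end{proof}

In the remaining proofs, $N$ and $G$ are the groups obtained for $d=3$. We will use the fact that a retract of a hyperbolic group is quasiconvex, and hence hyperbolic.

\begin{proof}[Proof of Corollary \ref{cor:pairs}]
Groups of cohomological dimension at most 1 are free, so $m\ge2$ is necessary. The condition $n\ge3$ is necessary by Gersten's theorem \cite{Ger96}.

Conversely, let $2\le m\le n$ and $n\ge3$. For every $k\ge2$ there is a torsion-free hyperbolic group $A_k$ of cohomological dimension $k$, for example the fundamental group of a closed hyperbolic $k$-manifold. The group $G*A_m*A_n$ is hyperbolic of dimension $n$. Its subgroup $N*A_m$ has dimension $m$ and a finite classifying space. This subgroup retracts onto $N$, so it is not hyperbolic.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:manifold}]
Let $M_0$ be a compact 4-manifold, built from handles of index at most 2, that is homotopy equivalent to the 2-complex of Theorem \ref{thm:main}. By Przytycki and \'Swi\k{a}tkowski \cite{PrSw09}, every closed 3-manifold has a flag-no-square triangulation. Choose one for $\partial M_0$, and let $T$ be its preimage in the universal cover of $M_0$. Then $T$ is a locally finite flag-no-square complex of dimension 3, on which $N$ acts freely and cocompactly. Let $W$ be the right-angled Coxeter group with nerve $T$, and put $\Lambda=W\rtimes N$.

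By Davis' reflection trick \cite[Section 11.1]{Dav08}, a finite index subgroup of $\Lambda$ is the fundamental group of a closed aspherical 4-manifold. Since $\Lambda$ retracts onto $N$, neither $\Lambda$ nor this subgroup is hyperbolic. It remains to embed $\Lambda$ in a hyperbolic group.

We first show that $\Lambda$ is hyperbolic relative to $N$. The Cayley graph $K$ of $W$ is the 1-skeleton of a CAT(0) cube complex whose vertex links are copies of $T$. The group $\Lambda$ acts on $K$ transitively on vertices, with vertex stabilizer $N$. It has finitely many orbits of edges, and its edge stabilizers are finite. By Bowditch's definition \cite{Bow12}, it suffices to check that $K$ is hyperbolic and \emph{fine}, which means that each edge lies in finitely many embedded cycles of each length.

The 1-skeleton of a CAT(0) cube complex is hyperbolic if there is a bound on the size of its isometrically embedded square grids \cite{CDEHV08}. In such a grid in $K$, each generator labeling a horizontal edge is adjacent in $T$ to each generator labeling a vertical edge. As $T$ has no induced 4-cycles, one of these two sets of generators spans a simplex. A geodesic labeled by the vertices of a simplex has length at most 4. So $K$ is hyperbolic.

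An embedded cycle of length $\ell$ in $K$ bounds a disc diagram with at most $\ell^2$ squares. Since the cycle is embedded, the diagram is a topological disc, and any two of its squares are joined by a chain of squares in which consecutive ones share an edge. Each edge of $K$ lies in finitely many squares, because $T$ is locally finite. So $K$ is fine.

Finally we apply Dahmani's combination theorem \cite[Theorem 0.1]{Dah03}: if $\Lambda$ is hyperbolic relative to $N$, and $N$ embeds in a finitely generated group $G$, then $\Lambda*_NG$ is hyperbolic relative to $G$. A group that is hyperbolic relative to a hyperbolic subgroup is hyperbolic \cite[Corollary 2.41]{Osi06}. Thus $\Lambda*_NG$ is a hyperbolic group containing $\Lambda$.
\end{proof}

\end{document}
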